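# Polynomial ergodic theorems and discrete Radon transforms on nilpotent groups of every step

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that polynomial ergodic averages for a measure-preserving action of any nilpotent group converge almost everywhere, for every $f\in L^p$ with $1<p<\infty$. This settles the linear case of the Furstenberg–Bergelson–Leibman conjecture, previously known up to step two. We also prove vector-valued maximal, variational and jump inequalities for these averages and for truncated singular Radon transforms, for all $1<p<\infty$.

## 1. Introduction

Let $S_1,\dots,S_J$ be invertible measure-preserving transformations of a $\sigma$-finite measure space $X$ which generate a nilpotent group of step at most $\sigma$. Let $P_1,\dots,P_J:\mathbb Z^k\to\mathbb Z$ be polynomials of degree at most $d$. Put $S(n)=S_1^{P_1(n)}\cdots S_J^{P_J(n)}$ and
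$$A_Nf(x)=N^{-k}\sum_{n\in\{1,\dots,N\}^k}f(S(n)x),\qquad H_Nf(x)=\sum_{0<|n|_\infty\le N}K(n)f(S(n)x).$$
Here $K\in C^1(\mathbb R^k\setminus\{0\})$ satisfies
$$|y|^k|K(y)|+|y|^{k+1}|\nabla K(y)|\le1\quad(|y|\ge1),\qquad \sup_{t\ge1}\Big|\int_{1\le|y|\le t}K\Big|\le1.\tag{K1}$$
For convergence of $H_N$ we also assume, as in [MST], that
$$\int_{t'<|y|_\infty\le t}K=0\qquad(1\le t'<t).\tag{K2}$$

For a sequence $(a_N)$, let $V^r$ be the supremum of $(\sum_i|a_{N_{i+1}}-a_{N_i}|^r)^{1/r}$ over $N_1<N_2<\cdots$. Let $N_\lambda$ be the largest number of pairs $N_1<N_1'\le N_2<N_2'\le\cdots$ with $|a_{N_i'}-a_{N_i}|>\lambda$. For a sequence of functions $F$ and a fixed $r>2$, put
$$\mathcal N_p(F)=\|V^r(F)\|_p+\sup_{\lambda>0}\|\lambda N_\lambda(F)^{1/2}\|_p .$$

**Theorem 1.** Let $1<p<\infty$ and $2<r<\infty$, and let $R_N$ be $A_N$ or $H_N$.

(a) For every sequence of functions $(f_\tau)$,
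$$\Big\|\Big(\sum_\tau\sup_N|R_Nf_\tau|^2\Big)^{1/2}\Big\|_{L^p(X)}\le C\Big\|\Big(\sum_\tau|f_\tau|^2\Big)^{1/2}\Big\|_{L^p(X)}.$$

(b) If $R_N=H_N$, assume also (K2). Then $\mathcal N_p\big((R_Nf)_N\big)\le C\|f\|_{L^p(X)}$. In particular, $R_Nf$ converges almost everywhere and in $L^p(X)$.

The constants depend only on $k,d,\sigma,p,r$.

Convergence fails for $p=1$, already along the squares [BM]. Taking $X$ to be the group itself gives $\ell^p$ bounds for discrete maximal and singular Radon transforms on every finitely generated nilpotent group. Another special case is the following.

**Corollary.** Let $P:\mathbb Z^k\times\mathbb Z^k\to\mathbb Z^l$ be a polynomial map with integer coefficients, of any degree $d$. Theorem 1 holds on $X=\mathbb Z^k\times\mathbb Z^l$ for the quasi-translation-invariant operators given by $S(n)(x,x')=(x-n,\,x'-P(x,n))$.

*Proof.* Write $P(x,n)=\sum_\gamma P_\gamma(x)n^\gamma$. Then $S(n)$ is a product of polynomial powers of the unit shifts in $x$ and of the maps $(x,x')\mapsto(x,x'-P_\gamma(x))$. These lie in the group of maps $(x,x')\mapsto(x+a,x'+\phi(x))$ with $\deg\phi\le d$, which is nilpotent of step at most $d+1$. ∎

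### Previous results

*Commuting transformations.* Here Theorem 1 is due to Bourgain [Bo] (averages), Ionescu and Wainger [IW] (singular integrals), Mirek, Stein and Trojan ([MST] and its sequel: maximal truncations, vector-valued and variational bounds), and Mirek, Stein and Zorin-Kranich [MSZ] (jumps).

*Step two.* Ionescu, Magyar and Wainger [IMW] proved $\ell^2$ boundedness of the singular transform for $k=1$. Ionescu, Magyar, Mirek and Szarek [IMMS] proved the maximal and pointwise theorems for averages, for $k=1$. They also bounded the lacunary $r$-variation for $r>\max(p,p')$.

*Quasi-translation-invariant operators.* Stein and Wainger [SW] proved $\ell^2$ bounds for the singular transform. The $\ell^p$ theory was known for degree at most two [IMSW].

### What is new

Theorem 1 removes the restriction on the step. It proves the linear case of the Furstenberg–Bergelson–Leibman conjecture ([BL]; [IMMS, Conjecture 1.1] with $m=1$), which [IMMS] calls its "primary goal" for general nilpotent groups. It also solves Problems 1–3 of [IMW], including their $L^p$ and multidimensional forms. To my knowledge these problems were open in every step at least three; see the recent discussion in [LMS]. The $\ell^p$ bounds for singular transforms along general polynomial sequences, and the full range $r>2$, appear to be new even in step two. The multilinear conjecture is not addressed here.

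### Method

We do not induct along the central series, and we do not approximate by continuous operators. The proof has three parts.

1. **A Weyl inequality in every step (§3).** As in [IMW, IMMS], we use high powers of $T^*T$. A product of maps into a group is a submersion wherever one factor is. Hence Birch's singular locus has large codimension, and the method of Birch [Bi] applies. We handle the different degrees in descending order, as in Schmidt's work and in [BHB]. The regularizing effect of products of morphisms is studied in [GH].

2. **An Ionescu–Wainger theorem on cubes (§4).** It does not involve the group law. We deduce it from a hypercontractive inequality of the type found in [KLLM, KLM], which Green and Sawhney [GS] applied to rational frequencies. The lifting to a product space is related to [Ta]. On $\mathbb Z^D$, a multiplier theorem for the same sets of fractions is in [KMPWW].

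3. **A Littlewood–Paley decomposition built from martingales (§5).** It allows us to run the bootstrap of Nagel–Stein–Wainger and [DR]. We separate small and large scales as in [Bo, MST], and long and short variations as in [JSW].

### Conventions and standard tools

Implied constants, and small constants $c>0$, may depend on $k,d,\sigma,p,r$. Implied constants may also depend on an arbitrarily small $\varepsilon>0$. We write $e(t)=e^{2\pi it}$ and $\|(h_j)\|_{p,2}=\|(\sum_j|h_j|^2)^{1/2}\|_p$. We have
$$\mathcal N_p(F)\le2\|V^2(F)\|_p,\qquad \mathcal N_p\Big(\sum_{a\ge1}F^a\Big)\lesssim\sum_a a^2\mathcal N_p(F^a).\tag{1.1}$$
The second bound follows from $N_\lambda(\sum F^a)\le\sum N_{\lambda/(2a^2)}(F^a)$. We use the Rademacher–Menshov inequality (see [MT])
$$V^2(a_0,\dots,a_{2^n})\le\sqrt2\sum_{l=0}^n\Big(\sum_{0\le m<2^l}|a_{(m+1)2^{n-l}}-a_{m2^{n-l}}|^2\Big)^{1/2}.\tag{1.2}$$

For $1<p<\infty$ and the conditional expectations $\mathbb E_i$ of a filtration, we use the following facts (see [HNVW, Chapters 3–4], [Bo], [JSW]).

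* Burkholder: martingale transforms with bounded coefficients are bounded on $L^p$.
* Stein: $\|(\mathbb E_{i_j}h_j)\|_{p,2}\lesssim\|(h_j)\|_{p,2}$.
* Lépingle, Pisier–Xu, Bourgain: $\mathcal N_p(F)\lesssim\sup_n\|F_n\|_p$ for every martingale $F$.
* Vector-valued Doob: $\|(\sup_i|\mathbb E_if_\tau|)_\tau\|_{p,2}\lesssim\|(f_\tau)\|_{p,2}$.

## 2. The universal group

### 2.1. Coordinates

Let $\mathfrak g$ be the free nilpotent Lie algebra over $\mathbb Q$ of step $\sigma$ on generators $Z_\gamma$, where $\gamma\in\mathbb N_0^k$ and $1\le|\gamma|\le\sigma d$. Grade it by giving $Z_\gamma$ weight $|\gamma|$. Choose a homogeneous basis containing the generators, with weights $d_1\le\dots\le d_D$, and put $d_\Sigma=\sum_l d_l$.

The Baker–Campbell–Hausdorff formula makes $\mathfrak g$ a group with identity $0$, inverse $x^{-1}=-x$, and law
$$(xy)_l=x_l+y_l+B_l(x,y).\tag{2.1}$$
The polynomial $B_l$ is homogeneous of weight $d_l$, and each of its monomials involves both $x$ and $y$. So it involves only coordinates of weight less than $d_l$. Multiplying the coordinates successively by suitable positive integers, we may assume that every $B_l$ has integer coefficients.

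Then $\Gamma=\mathbb Z^D$ is a group, and reduction modulo any integer is a homomorphism. The map
$$g(n)=\sum_\gamma n^\gamma Z_\gamma$$
sends $\mathbb Z^k$ to $\Gamma$. Its $l$-th coordinate is an integer form of degree $d_l$, possibly zero. Its coordinates of weight one are $n_1,\dots,n_k$. **All operators and statements below are understood for both $g$ and $g^{-1}=-g$.** The proofs are identical.

Put $|x|=\max_l(\epsilon_l|x_l|)^{1/d_l}$. If the constants $\epsilon_l>0$ are chosen successively small enough, (2.1) and the binomial theorem give $|xy|\le|x|+|y|$. Thus $\operatorname{dist}(x,y)=|x^{-1}y|$ is a metric on $\Gamma$. A ball of radius $N\ge1$ has $\asymp N^{d_\Sigma}$ points.

### 2.2. Reduction to $\Gamma$

The operator with weight $w:\mathbb Z^k\to\mathbb C$ is $Tf(x)=\sum_nw(n)f(xg(n))$. Call it *$j$-admissible* if $w$ is supported in $|n|_\infty\le2^j$ and, with fixed implied constants,
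$$\|w\|_\infty\lesssim2^{-jk},\qquad\|w(\cdot+u)-w\|_1\lesssim|u|_\infty2^{-j}\ \ (u\in\mathbb Z^k),\qquad\Big|\sum_n w(n)\Big|\lesssim2^{-j}.$$
The adjoint of a $j$-admissible operator is $j$-admissible.

Call a family $(R_N)_{N\ge1}$ with weights $W_N$ *regular* if $\|W_1\|_1\lesssim1$ and, for all $j\ge1$ and $2^{j-1}\le N<N'\le2^j$:

* $R_{N'}-R_N$ is $j$-admissible;
* $\|W_{N'}-W_N\|_1\lesssim(N'-N)2^{-j}$;
* $\sum_{2^{j-1}\le M<2^j}|W_{M+1}-W_M|\lesssim2^{-jk}$ pointwise.

**Theorem 2.** Every regular family satisfies the inequalities of Theorem 1(a) and (b) on $\ell^p(\Gamma)$.

*Deduction of Theorem 1.* The weights of $A_N$ are regular. Put $\kappa_N=\sum_{0<|n|_\infty\le N}K(n)$. Comparing sums with integrals, (K1) gives $|\kappa_N|\lesssim1$ and $|\kappa_{N+1}-\kappa_N|\lesssim1/N$. Hence the weights of $H_N-\kappa_NA_N$, which have sum zero, are regular. This suffices for (a). Under (K2) we have $|\kappa_{N'}-\kappa_N|\lesssim1/N$ for all $N'>N$, so the weights of $H_N$ are themselves regular.

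It remains to transfer the inequalities to $X$. We can write $S(n)=S(0)\prod_a\tilde S_a^{P_a(n)-P_a(0)}$, where $\tilde S_a$ is a conjugate of $S_a$. So we may assume $P_a(0)=0$.

Let $\mathfrak f$ be the free nilpotent Lie algebra over $\mathbb Q$ of step $\sigma$ on $X_1,\dots,X_J$, with its Baker–Campbell–Hausdorff law. By Magnus's theorem the $X_a$ generate a free nilpotent group $\mathsf F$ of step $\sigma$. In $\mathfrak f$ we have
$$X_1^{P_1(n)}\cdots X_J^{P_J(n)}=\sum_{1\le|\gamma|\le\sigma d}n^\gamma Y_\gamma$$
for some $Y_\gamma\in\mathfrak f$. Let $\Gamma_0\le\Gamma$ be generated by $g(\mathbb Z^k)$. The homomorphism $Z_\gamma\mapsto Y_\gamma$ maps $\Gamma_0$ into $\mathsf F$. Composing with $X_a\mapsto S_a$ gives an action $\pi$ of $\Gamma_0$ on $X$ with $\pi(g(n))=S(n)$.

Now use Calderón's argument. Fix $N_0$ and let $E=\{g(n)^{-1}:|n|_\infty\le N_0\}$. Since $\Gamma_0$ is amenable, there is a finite nonempty $\Phi\subset\Gamma_0$ with $|\Phi E|\le2|\Phi|$. Put $f_x(y)=f(\pi(y)^{-1}x)$ for $y\in\Phi E$, and $f_x=0$ elsewhere on $\Gamma$. For $y\in\Phi$ and $N\le N_0$,
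$$\sum_nW_N(n)f_x(yg(n)^{-1})=\sum_nW_N(n)f(S(n)\pi(y)^{-1}x).$$
Apply Theorem 2 to $f_x$, with $\lambda$ fixed in the case of jumps. Take $p$-th powers, integrate in $x$, divide by $|\Phi|$, and let $N_0\to\infty$. ∎

### 2.3. Cubes

For $\theta\in(\mathbb Q/\mathbb Z)^D$, let $q(\theta)$ be its order and let $e_\theta(x)=e(\theta\cdot x)$. Put $\mathcal R(H)=\{\theta:q(\theta)\le H\}$, so that $|\mathcal R(H)|\le H^{D+1}$.

**Lemma 3.** There are $\eta>0$ and nested partitions of $\Gamma$ into "cubes of level $i$", $i\ge0$, with the following properties. Each cube $C$ of level $i$ has $2^{id_\Sigma}$ points and diameter $O(2^i)$. Moreover
$$\#\{x\in C:\operatorname{dist}(x,\Gamma\setminus C)\le t\}\lesssim(t2^{-i})^\eta|C|\qquad(t\ge1),\tag{2.2}$$
$$|\operatorname{avg}_Ce_\theta|\lesssim(q(\theta)2^{-i})^\eta\qquad(\theta\ne0).\tag{2.3}$$

*Proof.* The dilation $\delta(x)=(2^{d_l}x_l)_l$ is an endomorphism of $\Gamma$. Call $a\in\Gamma$ a digit if $0\le a_l<2^{d_l}$ for all $l$, and let $c_0$ be the largest norm of a digit. Solving (2.1) one coordinate at a time, we see that each $x$ is uniquely of the form $\delta(\varphi(x))a$ with $\varphi(x)\in\Gamma$ and $a$ a digit. The cubes of level $i$ are the fibres of $\varphi^i$. They are nested and have the stated size. The diameter bound follows from $\operatorname{dist}(x,\delta^i\varphi^ix)\le c_02^i$.

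If $x=\delta(\varphi(x))a$, then $\varphi(xh)=\varphi(x)\varphi(ah)$. Consider the Markov chain $h\mapsto\varphi(ah)$, where $a$ is a uniformly random digit. A uniformly random $x\in C$ has $i$ independent uniform digits. So $\mathbb P(xh\in C)$ is the probability that the chain started at $h$ is at $0$ at time $i$.

The state $0$ is absorbing. Since $|\varphi(ah)|\le c_0+|h|/2$, the finite set $B_0=\{|h|\le2c_0+1\}$ is invariant. The state $0$ can be reached from every $h$. Indeed, let $h_l$ be the first nonzero coordinate of $h$. Take $a_l=0$ if $h_l>0$, and $a_l=2^{d_l}-1$ if $h_l<0$. By (2.1), the earlier coordinates of $\varphi(ah)$ vanish, and the $l$-th has modulus at most $|h_l|/2$. Repeating this leads to $0$. A finite absorbing chain is absorbed exponentially fast, so
$$\mathbb P(xh\notin C)\lesssim2^{-\eta i}\qquad(h\in B_0).$$

For (2.2) we may assume $2^{j-1}<t\le2^j$ with $0\le j\le i$. Suppose $x\in C$ is within distance $t$ of $x'\notin C$. Then $\varphi^jx'\in(\varphi^jx)B_0$, and $\varphi^jx'$ lies outside the cube $\varphi^jC$ of level $i-j$. Since $\varphi^jx$ is uniformly distributed in that cube, (2.2) follows.

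For (2.3), let $q=q(\theta)$ and $h\in\{0,\dots,q-1\}^D$, so that $|h|\lesssim q$. By (2.2), replacing $e_\theta(x)$ by $e_\theta(xh)$ changes the average by $O((q2^{-i})^\eta)$. As $h$ varies, $xh$ runs once through the residues modulo $q$, so the average over $h$ vanishes. ∎

Let $E_i$ be the conditional expectation on cubes of level $i$, and put $E_{i,\theta}f=e_\theta E_i(\overline{e_\theta}f)$. For fixed $\theta$ these are commuting orthogonal projections. Since $E_i\psi E_i=(E_i\psi)E_i$ for any bounded function $\psi$, (2.3) gives
$$\|E_{i,\theta}E_{i',\theta'}\|_{p\to p}\lesssim\big(q(\theta)q(\theta')2^{-\min(i,i')}\big)^\eta\qquad(\theta\ne\theta',\ 1\le p\le\infty).\tag{2.4}$$

## 3. A Weyl inequality in every step

In this section $\|\cdot\|$ without a subscript is the $\ell^\infty$ distance to the nearest integer point. For $b\ge1$ put $v=2bk$ and
$$F(n)=g(n^{(1)})^{-1}g(n^{(2)})\cdots g(n^{(2b-1)})^{-1}g(n^{(2b)}),\qquad n\in\mathbb C^v.$$
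Each coordinate $F_l$ is an integer form of degree $d_l$.

**Lemma 4.** For every $m\ge1$ there is $b\ge m$ such that $\Sigma=\{n\in\mathbb C^v:\operatorname{rank}dF(n)<D\}$ has codimension at least $m$.

*Proof.* Let $Y_b\subset\mathbb C^D$ be the Zariski closure of the image of $F$. These sets are irreducible and increase with $b$, so they equal a fixed set $Y$ for $b\ge b_0$. Then $Y\cdot Y\subset Y_{2b_0}=Y$.

If $y\in Y$, then $y^a=ay\in Y$ for all integers $a\ge1$, so $\mathbb Cy\subset Y$. Thus $Y$ is a closed subgroup, invariant under scalar multiplication. As $t\to0$,
$$t^{-1}\big((tx)(ty)\big)\to x+y,\qquad t^{-2}\big((tx)(ty)(-tx)(-ty)\big)\to[x,y].$$
So $Y$ is a Lie subalgebra. It contains $g(\mathbb C^k)$, hence every $Z_\gamma$, and therefore $Y=\mathbb C^D$. It follows that for $b=b_0$ the critical set $\Sigma_0$ is a proper algebraic subset.

Take $b=mb_0$. Then $F$ is a product of $m$ copies of the map for $b_0$, in separate variables. Left and right translations are diffeomorphisms, so $dF$ is onto whenever the differential of one factor is onto. Hence $\Sigma\subset\Sigma_0^m$. ∎

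Fix such $m$ and $b$. Constants may depend on them until $m$ is chosen in Proposition 6. A *box* is a product of intervals of integers. The next lemma is Birch's argument [Bi], with one extra squaring to avoid logarithmic losses.

**Lemma 5.** Let $t\in\{d_1,\dots,d_D\}$ and $1\le Z\le P$. Let $\alpha_l\in\mathbb R$ be given for those $l$ with $d_l=t$. At least one of the following holds.

(i) For every real polynomial $\Phi=\sum_{d_l=t}\alpha_lF_l+(\text{terms of degree}<t)$, and every box $\mathfrak B$ with at most $P$ points on each side,
$$\Big|\sum_{n\in\mathfrak B}e(\Phi(n))\Big|\lesssim P^vZ^{-m/2^t}.$$

(ii) There is an integer $1\le q\lesssim Z^{Dt}$ with $\|q\alpha_l\|\lesssim Z^{Dt}P^{-t}$ for all these $l$.

*Proof.* We may assume $P\ge2$. If $t=1$, the sum is a product of geometric sums. It is $O(P^vZ^{-2b})$ unless $\|\alpha_l\|\le Z/P$ for every $l$.

Let $t\ge2$. For $h=(h_1,\dots,h_{t-1})$ define the constant vectors
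$$\Psi^l(h)=\partial_{h_1}\cdots\partial_{h_{t-1}}\nabla F_l,\qquad \Psi(h)=\sum_{d_l=t}\alpha_l\Psi^l(h).$$
Let $\mathcal S$ be the sum in (i). Weyl differencing $t-1$ times, followed by one more application of Cauchy–Schwarz, gives
$$|P^{-v}\mathcal S|^{2^t}\lesssim P^{-v(t-1)}\sum_{|h|_\infty<P}\ \prod_{a=1}^v\min\big(1,(P\|\Psi_a(h)\|)^{-2}\big).$$

Fix $h_1,\dots,h_{t-2}$. Split the range of $h_{t-1}$ into orthants, and split $\mathbb T^v$ into half-open cells of side $1/\lceil P\rceil$. By linearity, the number of $h_{t-1}$ in one orthant with $\Psi(h)$ in one cell is at most $\#\{h_{t-1}:|h_{t-1}|_\infty<P,\ \|\Psi(h)\|<1/P\}$. The suprema of the product over the cells have bounded sum. So the sum over $h$ is
$$\lesssim\#\{h:|h|_\infty<P,\ \|\Psi(h)\|<1/P\}.$$

Davenport's shrinking lemma [Da, Lemma 12.6] states the following. If $\mathsf A$ is a real symmetric $v\times v$ matrix, $0<Y<X$, $XY\le1$ and $0<z\le1$, then
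$$\#\{u\in\mathbb Z^v:|u|_\infty<X,\ \|\mathsf Au\|<Y\}\lesssim_v z^{-v}\#\{u\in\mathbb Z^v:|u|_\infty<zX,\ \|\mathsf Au\|<zY\}.$$
Applying it to $h_1,\dots,h_{t-1}$ in turn, with $z=Z/P$, we obtain
$$|P^{-v}\mathcal S|^{2^t}\lesssim Z^{-v(t-1)}\#\{h:|h|_\infty<Z,\ \|\Psi(h)\|<Z^{t-1}P^{-t}\}.\tag{3.1}$$

Suppose that for some $h$ counted here the integer vectors $\Psi^l(h)$, $d_l=t$, are linearly independent. Their entries are $O(Z^{t-1})$. Cramer's rule gives (ii), with $q$ the modulus of a nonzero maximal minor.

Otherwise every such $h$ lies in the algebraic cone $V\subset\mathbb C^{v(t-1)}$ on which these vectors are dependent. We have $\Psi^l(n,\dots,n)=(t-1)!\,\nabla F_l(n)$. So the intersection of $V$ with the diagonal embeds in $\Sigma$. The diagonal has codimension $v(t-2)$ and meets every component of $V$ at $0$. By the affine dimension theorem,
$$\dim V\le\dim\Sigma+v(t-2)\le v(t-1)-m.$$
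Hence $V$ has $O(Z^{v(t-1)-m})$ integer points with $|h|_\infty<Z$, and (3.1) gives (i). ∎

For $N\ge1$ and a box $\mathfrak B\subset[-N,N]^v$, put $\mathcal S(\xi)=N^{-v}\sum_{n\in\mathfrak B}e(\xi\cdot F(n))$. Let $\mathfrak M(H)$ be the set of $\xi\in\mathbb T^D$ for which there are $q\le H$ and $a\in\mathbb Z^D$ with $|\xi_l-a_l/q|\le HN^{-d_l}$ for all $l$.

**Proposition 6.** One can choose $b=b(k,d,\sigma)$ so that, for all $N,H\ge1$,
$$\int_{\mathbb T^D}|\mathcal S|\lesssim N^{-d_\Sigma},\qquad\int_{\mathbb T^D\setminus\mathfrak M(H)}|\mathcal S|\lesssim H^{-1}N^{-d_\Sigma}.$$

*Proof.* We have $|\mathfrak M(H)|\lesssim H^{2D+1}N^{-d_\Sigma}$, and $\mathfrak M(H)=\mathbb T^D$ for $H\ge N^{d_D}$. By dyadic summation it suffices to prove
$$|\mathcal S(\xi)|\lesssim H^{-2D-2}\qquad(\xi\notin\mathfrak M(H)).\tag{3.2}$$
We may assume that $H$ is large and $H<N^{d_D}$.

Put $\Lambda=(D+2)d_D+1$ and $H_t=H^{\Lambda^{-t}}$. Let $(*_t)$ be the assertion that there are $q\le H_t$ and integers $a_l$ with $|\xi_l-a_l/q|\le H_tN^{-d_l}$ whenever $d_l\ge t$. Then $(*_{d_D+1})$ holds vacuously, and $(*_1)$ fails. Choose $t$ such that $(*_{t+1})$ holds, with denominator $q$, and $(*_t)$ fails. Necessarily $t$ is one of the weights.

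Put $Z=H_{t+1}\le N^{1/3}$ and $P=N/Z^2\ge Z$. Split $\mathfrak B$ into $O((N/P)^v)$ sets $\{n_0+qu:u\in\mathfrak B'\}$, where $\mathfrak B'\subset[0,P-1]^v$ is a box. On each set, the part of the phase with $d_l>t$ equals, modulo $1$ and up to a constant,
$$\sum_{d_l>t}(\xi_l-a_l/q)\big(F_l(n_0+qu)-F_l(n_0)\big).$$
Since $qP\le N/Z$, this is a polynomial in $u/P$ with bounded coefficients. Partial summation removes it, at the cost of a constant factor and a supremum over sub-boxes.

Lemma 5 applies to the remaining phase, with $\alpha_l=q^t\xi_l$. Alternative (ii) would give a multiple $q'\lesssim Z^{(D+1)t}$ of $q$ with $\|q'\xi_l\|\lesssim Z^{(D+2)t}N^{-t}$ for $d_l=t$. As $H_t=Z^\Lambda$ and $Z$ is large, this would imply $(*_t)$. So (i) holds, and $|\mathcal S(\xi)|\lesssim Z^{-m/2^t}$. Since $\Lambda$ does not depend on $m$, taking $m$ large gives (3.2). ∎

**Proposition 7 (operator Weyl inequality).** Let $T$ be $j$-admissible, $0\le i\le j$, $H\ge1$ and $\|h\|_{\ell^2(\Gamma)}\le1$. Then
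$$\|Th\|_2\lesssim\tau^c,\qquad\text{where }\ \tau=H^{-1}+H2^{i-j}+\sum_{\theta\in\mathcal R(H)}\|E_{i,\theta}h\|_2 .$$

*Proof.* Put $N=2^j$. First let $T$ have weight $N^{-k}1_B$, where $B\subset[-N,N]^k$ is a box. With $\mathfrak B=B^{2b}$, Fourier inversion in $\mathbb Z^D$ gives
$$(T^*T)^bh(x)=N^{-v}\sum_{n\in\mathfrak B}h(xF(n))=\int_{\mathbb T^D}\mathcal S(\xi)\sum_{y\in\Omega_x}e\big(-\xi\cdot(x^{-1}y)\big)h(y)\,d\xi.$$
Here $\Omega_x$ is the union of the cubes of level $i$ that meet $xF(\mathfrak B)$. It lies in a ball of radius $O(N)$ about $x$. By Proposition 6, the set $\xi\notin\mathfrak M(H)$ contributes $O(H^{-1}N^{-d_\Sigma}\sum_{\Omega_x}|h|)$.

Let $\xi=a/q+\beta\in\mathfrak M(H)$, and let $C\subset\Omega_x$ be a cube of level $i$. By (2.1), $(x^{-1}y)_l$ varies by $O(2^iN^{d_l-1})$ as $y$ ranges over $C$. So $\beta\cdot(x^{-1}y)$ varies by $O(H2^{i-j})$. The function $y\mapsto e(-(a/q)\cdot(x^{-1}y))$ is $q$-periodic. It is therefore a combination of the $\overline{e_\theta}$, $\theta\in\mathcal R(H)$, with coefficients of modulus at most one. Thus
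$$\Big|\sum_{y\in C}e\big(-\xi\cdot(x^{-1}y)\big)h(y)\Big|\lesssim\sum_{y\in C}\Big(H2^{i-j}|h(y)|+\sum_{\theta\in\mathcal R(H)}|E_{i,\theta}h(y)|\Big).$$
Proposition 6 and the $\ell^2$ boundedness of ball averages now give $\|(T^*T)^bh\|_2\lesssim\tau$. By the spectral theorem, $\|Th\|_2^{2b}\le\langle(T^*T)^bh,h\rangle\lesssim\tau$.

For a general admissible weight $w$ and $0<\lambda\le1$, split $[-N,N]^k$ into $O(\lambda^{-k})$ boxes of diameter at most $\lambda N$. Replacing $w$ by its mean on each box changes it by $O(\lambda)$ in $\ell^1$, by the discrete Poincaré inequality. Hence $\|Th\|_2\lesssim\lambda+\lambda^{-k}\tau^{1/(2b)}$. Optimize in $\lambda$. ∎

## 4. An Ionescu–Wainger theorem on cubes

On a finite product of finite probability spaces, let $\mathbb E_\ell$ be the average in the $\ell$-th variable. For a set $A$ of variables put $\mathbb E_A=\prod_{\ell\in A}\mathbb E_\ell$ and $L_A=\prod_{\ell\in A}(I-\mathbb E_\ell)$. Put $\mathcal T_\rho=\prod_\ell(\mathbb E_\ell+\rho(I-\mathbb E_\ell))$. The following is a form of global hypercontractivity [KLLM, KLM].

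**Lemma 8.** For $2\le p<\infty$ there is $\rho=\rho(p)\in(0,1)$ such that every Hilbert-space-valued function $G$ satisfies
$$\|\mathcal T_\rho G\|_p^p\le\sum_A\mathbb E_A\big(\mathbb E_{A^c}|L_AG|^2\big)^{p/2}.$$

*Proof.* In one variable, write $G=a+Y$ with $a=\mathbb EG$. By Taylor's formula and $\mathbb EY=0$,
$$\mathbb E|a+\rho Y|^p\le|a|^p+C_p\rho^2\big(|a|^{p-2}\mathbb E|Y|^2+\mathbb E|Y|^p\big)\le(\mathbb E|G|^2)^{p/2}+\mathbb E|Y|^p,$$
provided $C_p\rho^2\le1$.

In general, let $\mathcal T'$ and $\mathbb E'$ act in all variables but the first. The one-variable case gives
$$\|\mathcal T_\rho G\|_p^p\le\mathbb E'(\mathbb E_1|\mathcal T'G|^2)^{p/2}+\mathbb E_1\mathbb E'|\mathcal T'L_{\{1\}}G|^p.$$
Apply the induction hypothesis to both terms. In the first, regard $G$ as taking values in $L^2$ of the first variable; this yields the sets $A\not\ni1$. The second term yields the sets $A\ni1$. ∎

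Let $s\ge1$, $R=2^s$, $Q=Q_s=R!$ and $\mathbb K=(\mathbb Z/Q\mathbb Z)^D$. Let $\Omega$ be either a cube of level $2s^2$ or the full period $\{0,\dots,Q-1\}^D$. Give $\Omega$ and $\mathbb K$ their uniform probability measures. For $f$ on $\Omega$, put $\hat f(\theta)=\operatorname{avg}_\Omega f\overline{e_\theta}$, and define a function on $\mathbb K$ by
$$\mathcal L_\Omega f=\sum_{\theta\in\mathcal R(R)}\hat f(\theta)e_\theta.$$

**Proposition 9.** For $1<p<\infty$ we have $\|\mathcal L_\Omega f\|_{L^p(\mathbb K)}\lesssim R^\varepsilon\|f\|_{L^p(\Omega)}$.

*Proof.* We use only the following consequence of (2.3), which is trivial for the full period. For each fixed $M$,
$$|\operatorname{avg}_\Omega e_\theta|\lesssim_MR^{-M}\quad\text{if $\theta\neq0$ is a sum of at most $M$ elements of }\mathcal R(R).\tag{4.1}$$

*Step 1: Bessel's inequality in a residue class.* For $u\le R$ and a residue $\kappa$ modulo $u$, let
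$$\nu_{u,\kappa}(x)=u^D1_{x\equiv\kappa\,(\mathrm{mod}\ u)}=\sum_{q(\theta')\mid u}e_{\theta'}(x-\kappa).$$
Consider the functions $e_\theta$ with $\theta\in\mathcal R(R)$ and $(q(\theta),u)=1$. For two such frequencies $\theta_1,\theta_2$, and $q(\theta')\mid u$, the sum $\theta'+\theta_1-\theta_2$ vanishes only if $\theta'=0$ and $\theta_1=\theta_2$. By (4.1), their Gram matrix in $L^2(\Omega,\nu_{u,\kappa})$ has norm $O(1)$, and $\operatorname{avg}_\Omega\nu_{u,\kappa}\lesssim1$. Hence
$$\sum_{\theta\in\mathcal R(R),\ (q(\theta),u)=1}|\widehat{f\nu_{u,\kappa}}(\theta)|^2\lesssim\operatorname{avg}_\Omega|f|^2\nu_{u,\kappa}\lesssim\|f\|_\infty^2.\tag{4.2}$$

*Step 2: the case $p\ge2$.* By the Chinese remainder theorem, $\mathbb K=\prod_\ell\mathbb K_\ell$ over the primes $\ell\le R$. Let $\omega(\theta)$ be the number of primes dividing $q(\theta)$. For any fixed $C\geq1$, the divisor bound gives $C^{\omega(\theta)}\lesssim R^\varepsilon$ on $\mathcal R(R)$. Put
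$$G=\sum_{\theta\in\mathcal R(R)}\rho^{-\omega(\theta)}\hat f(\theta)e_\theta,$$
so that $\mathcal T_\rho G=\mathcal L_\Omega f$. The operator $L_A$ keeps exactly those $\theta$ for which every prime in $A$ divides $q(\theta)$.

Let $\mathbb K_A=\prod_{\ell\in A}\mathbb K_\ell$. Define a Hilbert-space-valued function on the disjoint union of the probability spaces $\mathbb K_A$ by
$$\mathcal Wf(A,\kappa_A)=L_AG(\kappa_A,\cdot)\in L^2(\mathbb K_{A^c})\subset L^2(\mathbb K).$$
Lemma 8 says that $\|\mathcal L_\Omega f\|_p\le\|\mathcal Wf\|_p$. The operator $\mathcal W$ is linear. By interpolation, with $\rho$ fixed, it suffices to bound it by $O(R^\varepsilon)$ on $L^2$ and on $L^\infty$.

On $L^2$, the first inequality in (4.2) with $u=1$ gives
$$\|\mathcal Wf\|_2^2=\sum_\theta(2\rho^{-2})^{\omega(\theta)}|\hat f(\theta)|^2\lesssim R^\varepsilon\|f\|_2^2.$$

For $L^\infty$, fix $A$ and $\kappa=\kappa_A$. Each frequency of $L_AG$ is uniquely $\theta'+\theta''$, where $q'=q(\theta')$ has exactly the prime divisors $A$, and $q(\theta'')\le R/q'$ is coprime to $q'$. The number of possible $q'$ is at most $R^\varepsilon\prod_{\ell\in A}(\ell^\varepsilon-1)^{-1}\lesssim R^\varepsilon$. For fixed $q'$, Möbius inversion gives
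$$\sum_{q(\theta')=q'}\hat f(\theta'+\theta'')e_{\theta'}(\kappa)=\sum_{u\mid q'}\mu(q'/u)\,\widehat{f\nu_{u,\kappa}}(\theta'').$$
The $e_{\theta''}$ are orthonormal on $\mathbb K_{A^c}$. So (4.2) and the divisor bound give $\|L_AG(\kappa,\cdot)\|_2\lesssim R^{3\varepsilon}\|f\|_\infty$, as required.

*Step 3: the case $p<2$.* For a function $G$ on $\mathbb K$, the function $\mathcal L_\Omega^*G$ is the restriction to $\Omega$ of $\tilde G=\sum_{\theta\in\mathcal R(R)}\hat G(\theta)e_\theta$. Let $n$ be an even integer. Expanding the $n$-th power and using (4.1),
$$\operatorname{avg}_\Omega|\tilde G|^n=\|\tilde G\|_{L^n(\mathbb K)}^n+O_n(\|G\|_1^n).$$
By Step 2 for the full period, $\|\tilde G\|_{L^n(\mathbb K)}\lesssim_n R^\varepsilon\|G\|_n$. Duality proves the proposition for $p=n/(n-1)$, and interpolation completes the proof. ∎

Apply $\mathcal L_\Omega$ on every cube of level $2s^2$. This gives an operator $\mathcal L:\ell^p(\Gamma)\to L^p(\Gamma\times\mathbb K)$,
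$$\mathcal Lf(x,\kappa)=\sum_{\theta\in\mathcal R(2^s)}E_{2s^2}(\overline{e_\theta}f)(x)\,e_\theta(\kappa).$$
By Proposition 9 and the orthogonality of characters on $\mathbb K$,
$$\|\mathcal L\|_{p\to p}+\|\mathcal L^*\|_{p\to p}\lesssim2^{\varepsilon s},\qquad\sum_{\theta\in\mathcal R(2^s)}E_{i,\theta}=\mathcal L^*(E_i\otimes I)\mathcal L\quad(i\ge2s^2).\tag{4.3}$$

## 5. A Littlewood–Paley decomposition

For $s\ge1$ and $j\ge4s^2$, put
$$\Theta_{j,s}=\begin{cases}\mathcal R(2^s)&\text{if }4s^2\le j<4^{s+1},\\ \{\theta:q(\theta)\mid Q_s\}&\text{if }j\ge4^{s+1},\end{cases}\qquad \Delta_{j,s}=\sum_{\theta\in\Theta_{j,s}}(E_{j-2s,\theta}-E_{j+2s,\theta}).$$
Put $\Delta_{j,s}=I$ if $1\le j<4s^2$, and $\Delta_{j,0}=0$. Finally put $U_{j,s}=\Delta_{j,s+1}-\Delta_{j,s-1}$. All these operators are self-adjoint.

**Proposition 10.** Let $1<p<\infty$.

(i) $\|\Delta_{j,s}\|_{2\to2}\lesssim1$. If $T$ is $j$-admissible, then $\|TU_{j,s}\|_{2\to2}+\|U_{j,s}T\|_{2\to2}\lesssim2^{-cs}$.

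(ii) $I=\sum_{s\ge1}U_{j,s}\Delta_{j,s}+\mathcal E_j$, where the sum is finite and $\|\mathcal E_j\|_{p\to p}\lesssim2^{-cj}$.

(iii) $\|(\Delta_{j,s}h_j)_j\|_{p,2}\lesssim2^{\varepsilon s}\|(h_j)\|_{p,2}$ and $\|(\Delta_{j,s}f)_j\|_{p,2}\lesssim2^{\varepsilon s}\|f\|_p$.

(iv) $\mathcal N_p\big((\sum_{j\le n}\Delta_{j,s}h_j)_{n\ge0}\big)\lesssim2^{\varepsilon s}\|(h_j)\|_{p,2}$.

*Proof.* Call a quantity *negligible* if it is $O(2^{-cj})$. Suppose $j\ge4s^2$, so that $j-2s\ge j/2$. The size of $\Theta=\Theta_{j,s}$ and the orders of its elements are at most $2^{O(\sqrt j\log j)}$. So at levels at least $j/2$, the errors in (2.3) and (2.4) remain negligible after summation over $\Theta\times\Theta$. In particular, on any cube $C$ of level at least $j/2$, the Gram matrix of $(e_\theta)_{\theta\in\Theta}$ has bounded norm:
$$\operatorname{avg}_C\Big|\sum_{\theta\in\Theta}c_\theta e_\theta\Big|^2\lesssim\sum_\theta|c_\theta|^2,\qquad\sum_{\theta\in\Theta}|\operatorname{avg}_Cf\overline{e_\theta}|^2\lesssim\operatorname{avg}_C|f|^2.\tag{5.1}$$

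**(i)** By (5.1), the operator $\Pi_i=\sum_{\theta\in\Theta}E_{i,\theta}$ has norm $O(1)$ on $\ell^2$ for $i\ge j/2$. This gives the first claim. By taking differences and adjoints, the second reduces to
$$\|T(I-\Delta_{j,s})\|_{2\to2}\lesssim2^{-cs}.$$
This is trivial if $s=0$ or $j<4s^2$. Otherwise $I-\Delta_{j,s}=(I-\Pi_{j-2s})+\Pi_{j+2s}$, and we treat the two terms separately. Let $\|f\|_2=1$.

First let $i=j-2s$ and $h=(I-\Pi_i)f$. For $\theta\in\mathcal R(2^s)\subset\Theta$ we have $E_{i,\theta}h=-\sum_{\theta'\ne\theta}E_{i,\theta}E_{i,\theta'}f$. The sum of the norms of these functions is negligible. Proposition 7 with $H=2^s$ gives $\|Th\|_2\lesssim2^{-cs}$.

Now let $i=j+2s$ and $\phi=\Pi_if$. On a cube $C$ of level $i$ we have $\phi=\sum_\theta c_{C,\theta}e_\theta$, where $c_{C,\theta}=\operatorname{avg}_Cf\overline{e_\theta}$. Choose $t\asymp2^j$ with $|g(n)|\le t$ for $|n|_\infty\le2^j$. Let $\partial_t$ be the set of points within distance $t$ of the complement of their cube of level $i$.

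If $x\in\partial_t$ and $|n|_\infty\le 2^j$, then $xg(n)\in\partial_{2t}$. The set $\partial_{2t}$ is covered by cubes of level $j$ contained in $\partial_{O(t)}$. Applying (5.1) on these smaller cubes, and then (2.2) and (5.1) on the cubes of level $i$, we get
$$\|1_{\partial_t}T\phi\|_2^2\lesssim\|1_{\partial_{2t}}\phi\|_2^2\lesssim2^{-2\eta s}\sum_C|C|\sum_\theta|c_{C,\theta}|^2\lesssim2^{-2\eta s}.$$

If $x\in C\setminus\partial_t$, then $T\phi(x)=\sum_\theta c_{C,\theta}\sum_nw(n)e_\theta(xg(n))$. The function $n\mapsto e_\theta(xg(n))$ is periodic modulo $q=q(\theta)$. Averaging over shifts of $n$ by $\{0,\dots,q-1\}^k$ and using admissibility shows that the inner sum is $O(q2^{-j})$. So $|T\phi(x)|$ is at most a negligible multiple of $E_i|f|(x)$. This proves (i).

**(ii)** We have $\Delta_{j,0}=0$, and $\Delta_{j,s}=I$ for large $s$. Hence
$$\sum_{s\ge1}U_{j,s}\Delta_{j,s}=I+\sum_{s\ge1}(\Delta_{j,s+1}\Delta_{j,s}-\Delta_{j,s}\Delta_{j,s+1}).$$
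A commutator vanishes unless $4(s+1)^2\le j$. In that case expand it in the $E_{i,\theta}$. The terms with equal frequencies cancel, and the rest are negligible in total by (2.4).

**(iii)** Fix $s$. We prove the first inequality together with
$$\Big\|\sum_j\epsilon_j\Delta_{j,s}\Big\|_{p\to p}\lesssim2^{\varepsilon s}\tag{5.2}$$
for finitely supported sequences with $|\epsilon_j|\le1$.

For any filtration, the operators $\mathbb E_{j-2s}-\mathbb E_{j+2s}$ satisfy both bounds with constant $O(s)$, by the inequalities of Stein and Burkholder. There are three ranges of $j$.

* For $j<4s^2$, both bounds are trivial.
* For $4s^2\le j<4^{s+1}$, (4.3) gives $\Delta_{j,s}=\mathcal L^*((E_{j-2s}-E_{j+2s})\otimes I)\mathcal L$. Both bounds follow, since $\mathcal L$ and $\mathcal L^*$ extend to $\ell^2$-valued functions by the Marcinkiewicz–Zygmund theorem.
* For $j\ge4^{s+1}$, let $\tilde E_i$ be the conditional expectation on the intersections of cubes of level $i$ with residue classes modulo $Q=Q_s$. If $x$ lies in the cube $C$ of level $i\ge j/2$, then
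$$\Pi_if(x)=\frac{Q^D}{|C|}\sum_{y\in C,\ y\equiv x\,(\mathrm{mod}\ Q)}f(y)=\Pi_i1(x)\cdot\tilde E_if(x).$$
By (2.3), $\|\Pi_i1-1\|_\infty$ is negligible. So $\Delta_{j,s}$ differs from $\tilde\Delta_j=\tilde E_{j-2s}-\tilde E_{j+2s}$ by an operator of negligible norm on $\ell^p$. These errors are summable in $j$.

Khinchine's inequality and (5.2) give the second inequality in (iii). Its dual form is
$$\Big\|\sum_j\Delta_{j,s}h_j\Big\|_p\lesssim2^{\varepsilon s}\|(h_j)\|_{p,2}.\tag{5.3}$$
The same argument gives (5.3) for the $\tilde\Delta_j$.

**(iv)** For the terms with $j<4^{s+1}$, use (1.1) and (1.2). This produces $O(s)$ square functions $(\sum_{I}|\sum_{j\in I}\Delta_{j,s}h_j|^2)^{1/2}$, each over disjoint intervals $I$. Each is bounded by Khinchine's inequality and (5.3).

For $j\ge4^{s+1}$, replace $\Delta_{j,s}$ by $\tilde\Delta_j$. The errors are summable in $\ell^p$, so their contribution is controlled through $V^1$. Split the indices into residue classes modulo $4s$. Within one class and for any $n_0$, the sums $\sum_{n<j\le n_0}\tilde\Delta_jh_j$ form a martingale as $n$ decreases. The martingale bound for $\mathcal N_p$, together with (5.3) and (1.1), completes the proof. ∎

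## 6. Proof of Theorem 2

Let $M_jf(x)$ be the average of $f(xg(n))$ over $|n|_\infty\le2^j$. Call $p_0\in(1,\infty)$ *good* if
$$\|(M_jh_j)\|_{p_0,2}\lesssim\|(h_j)\|_{p_0,2}$$
for both $g$ and $g^{-1}$. The exponent $2$ is good, and the dual of a good exponent is good.

**Lemma 11.** Let $p_0$ be good. Let $p=2$, or let $p$ lie strictly between $2$ and $p_0$. Then $\mathcal N_p((R_Nf)_N)\lesssim\|f\|_p$ for every regular family.

*Proof.* Let $N^*$ be the largest power of $2$ not exceeding $N$. Pointwise,
$$V^2\big((R_Nf-R_{N^*}f)_N\big)\lesssim \mathsf Sf:=\Big(\sum_{j\ge1}V^2(R_Nf:2^{j-1}\le N\le2^j)^2\Big)^{1/2}.$$
By (1.1), it suffices to treat the sequence $(R_{2^n}f)_n$ and the function $\mathsf Sf$.

*Dyadic scales.* The operator $T_j=R_{2^j}-R_{2^{j-1}}$ is $j$-admissible. Insert the identity of Proposition 10(ii) on its right, and the adjoint identity on its left:
$$T_j=\sum_{s,t\ge1}\Delta_{j,t}\,(U_{j,t}T_jU_{j,s})\,\Delta_{j,s}+O_{\ell^p\to\ell^p}(2^{-cj}).$$
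The errors are summable.

Consider the map $(h_j)\mapsto(U_{j,t}T_jU_{j,s}h_j)$. By Proposition 10(i), its norm for $\|\cdot\|_{2,2}$ is $O(2^{-c\max(s,t)})$. Since $|T_jh|\lesssim M_j|h|$ and $p_0$ is good, Proposition 10(iii) bounds its norm for $\|\cdot\|_{p_0,2}$ by $O(2^{\varepsilon(s+t)})$. Interpolating, with $\varepsilon$ small, we find that its norm for $\|\cdot\|_{p,2}$ is $O(2^{-c(s+t)})$. Now (1.1) and Proposition 10(iv) and (iii) give
$$\mathcal N_p\big((R_{2^n}f)_n\big)\lesssim\|f\|_p+\sum_{s,t}s^2t^2\,2^{\varepsilon t}\,2^{-c(s+t)}\,2^{\varepsilon s}\|f\|_p\lesssim\|f\|_p .$$

*Short variations.* For $0\le l<j$, divide $[2^{j-1},2^j]$ into $2^l$ equal intervals. Let $T_{j,l,m}$, $0\le m<2^l$, be the increments of $R_N$ over them. By regularity these operators are $j$-admissible, and
$$\|T_{j,l,m}\|_{2\to2}\lesssim2^{-l},\qquad\sum_m|T_{j,l,m}h|\lesssim M_j|h|.$$
By (1.2),
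$$\|\mathsf Sf\|_p\lesssim\sum_{l\ge0}\big\|(T_{j,l,m}f)_{j>l,\,m}\big\|_{p,2}.$$
Expand $f$ by Proposition 10(ii). The errors $\mathcal E_jf$ contribute $O(\sum_jj2^{-cj}\|f\|_p)$.

Consider the map $(h_j)_j\mapsto(T_{j,l,m}U_{j,s}h_j)_{j,m}$. Its squared norm for $\|\cdot\|_{2,2}$ is
$$\lesssim2^l\min(2^{-l},2^{-cs})^2\le2^{-l/2}2^{-cs/2}.$$
Its norm for $\|\cdot\|_{p_0,2}$ is $O(2^{\varepsilon s})$. So its norm for $\|\cdot\|_{p,2}$ is $O(2^{-c(l+s)})$. Take $h_j=\Delta_{j,s}f$, use Proposition 10(iii), and sum over $l$ and $s$. ∎

**All exponents.** Let $p_*\in[1,2]$ be the infimum of the good exponents. The averages over $|n|_\infty\le N$ form a regular family. So Lemma 11 bounds $f\mapsto\sup_j|M_jf|$ on $\ell^p$ for $p=2$ and for $p_*<p<2$.

For such $p$, positivity shows that $(h_j)\mapsto(M_jh_j)$ is bounded on $\ell^p(\Gamma;\ell^\infty)$. It is also bounded on $\ell^1(\Gamma;\ell^1)$. By interpolation, $2p/(p+1)$ is good. Hence $p_*\le2p_*/(p_*+1)$, which forces $p_*=1$.

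Thus there are good exponents arbitrarily close to $1$ and, by duality, arbitrarily large ones. Lemma 11 now proves (b) for all $1<p<\infty$.

**The vector-valued inequality.** Repeat the proofs of Proposition 10(iv) and Lemma 11 for $f=(f_\tau)$, with $\mathcal N_p$ replaced by the seminorm
$$\Big\|\Big(\sum_\tau\sup_{N,N'}|F_{N,\tau}-F_{N',\tau}|^2\Big)^{1/2}\Big\|_p .$$
It is dominated by $\|(V^2(F_\tau))_\tau\|_{p,2}$. The pointwise inequalities in those proofs apply to each $\tau$ separately. The linear estimates between Hilbert-space-valued $\ell^p$ spaces remain true with the extra index $\tau$, by the Marcinkiewicz–Zygmund theorem. The only other input was the martingale bound for $\mathcal N_p$, which is replaced by the vector-valued Doob inequality. Adding the trivial bound for $R_1$ gives (a).

This proves Theorem 2, and with it Theorem 1. ∎
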